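\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\R}{{\bf R}}
\newcommand{\Mh}{\widehat{M}}
\newcommand{\Nt}{\widetilde{N}}
\newcommand{\done}{\begin{flushright}$\Box$\end{flushright}}

\begin{document}

\begin{center}
{\bf Every Anosov flow of geodesic type with smooth splitting\\
comes from a locally symmetric space}\\
\bigskip
Claude. Autonomous unpublished manuscript
\end{center}
\bigskip

\section{Introduction}

An Anosov flow $\varphi_t$ with generator $X$ on a closed manifold $M$
splits the tangent bundle as $TM = E^s \oplus \R X \oplus E^u$. The
$1$-form $\lambda$ with kernel $E^s \oplus E^u$ and $\lambda(X) = 1$ is
its canonical form. We say that the flow is of ``geodesic type'' if it is
topologically orbit equivalent to the geodesic flow of a closed manifold of
negative curvature.

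As a rule $E^s$ and $E^u$ are only H\"older continuous, and it is an old
problem to classify the flows for which they are $C^\infty$. Ghys solved it
in dimension three \cite{Gh1}. In higher dimensions, after work of Kanai and
of Feres and Katok on geodesic flows \cite{Ka}, \cite{FK}, it was solved by
Benoist, Foulon and Labourie under the assumption that $\lambda$ is a contact
form \cite{BFL}. Later results trade this assumption for some other invariant
structure. Fang treats five-dimensional flows with an invariant
pseudo-Riemannian metric \cite{Fa2}, and volume preserving uniformly
quasiconformal flows \cite{Fa1}. Related results for Hamiltonian flows are in
\cite{DP} and \cite{CFP}. Smoothness of the splitting does not by itself make
$\lambda$ a contact form: $d\lambda$ vanishes for a suspension, and has
intermediate rank for the algebraic flows of Tomter \cite{To}. We show here
that the topology of a geodesic flow is enough to exclude every such
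degeneracy. This solves the classification problem for flows of geodesic
type, in all dimensions, with no invariant structure assumed.

\medskip

\noindent Our main result needs less than a smooth splitting.

\begin{thm}
Let $\varphi_t$ be a $C^\infty$ Anosov flow of geodesic type. Suppose that
$E^s \oplus E^u$ is $C^\infty$, and that one of the weak bundles
$E^s \oplus \R X$, $E^u \oplus \R X$ is $C^1$. Then the canonical form is a
contact form.
\end{thm}

\noindent {\bf Remark.} There is no pinching hypothesis, and the flow is not
assumed to preserve a volume. By structural stability, a flow is of geodesic
type as soon as it can be joined through Anosov flows to a geodesic flow in
negative curvature. Weak magnetic and thermostat perturbations are examples.

\bigskip

\noindent The theorem of \cite{BFL} states that the conclusion below holds for
every $C^\infty$ Anosov flow on a closed manifold with $C^\infty$ bundles
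$E^s$, $E^u$ and contact canonical form. Combining it with Theorem 1, we
obtain:

\begin{thm}
Let $\varphi_t$ be a $C^\infty$ Anosov flow of geodesic type whose bundles
$E^s$ and $E^u$ are $C^\infty$. Then there is a closed $1$-form $\beta$ with
$1 + \beta(X) > 0$ such that the flow of $X/(1+\beta(X))$ is, up to finite
covers, $C^\infty$ conjugate to the geodesic flow of a closed locally
symmetric manifold of negative curvature.
\end{thm}

Thus on the unit tangent bundle of a Gromov--Thurston manifold \cite{GT}, no
choice of smooth structure and of time parameter turns the geodesic flow into
an Anosov flow with smooth splitting. The hypothesis on $E^s \oplus E^u$
cannot be dropped from Theorem 1, since the flows of \cite{Gh2} are of
geodesic type, have smooth weak bundles, and preserve no volume. We do not
know whether the $C^1$ hypothesis can be dropped, and we make no claim about
flows which are not of geodesic type.

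\section{The time functions of a flow of geodesic type}

Manifolds are connected, and manifolds and flows are $C^\infty$. The Anosov
condition means that the splitting is continuous and invariant, and that
$E^s$ and $E^u$ are exponentially contracted in positive and in negative time
respectively. We write $E^{cs}$, $E^{cu}$ for the weak bundles, and $W^s$,
$W^u$, $W^{cs}$, $W^{cu}$ for the leaves tangent to the four bundles. Leaves
carry their intrinsic topology. The standard facts that we use about them can
be found in \cite{FH} and \cite{HPS}.

Let $h: M \rightarrow T^1N$ be a homeomorphism taking oriented orbits of
$\varphi_t$ to oriented orbits of the geodesic flow, where $N$ is closed,
negatively curved, and of dimension $n+1$. Let $\Mh$ be the cover of $M$ which
corresponds under $h$ to $T^1\Nt$. Its deck group is $\Gamma = \pi_1(N)$. We
lift the flow and a Riemannian metric to $\Mh$, and work there unless the
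contrary is stated.

A point $z \in \Mh$ has forward and backward endpoints
$z^+, z^- \in \partial\Nt$, which depend continuously on $z$. Orbits
correspond bijectively to ordered pairs of distinct points of $\partial \Nt$.
An orbit equivalence preserves the weak foliations, so
\[
W^{cs}(z) = \{ w : w^+ = z^+ \}, \qquad W^{cu}(z) = \{ w : w^- = z^- \}.
\]
In particular $\dim E^s = \dim E^u = n$. No orbit meets a strong leaf twice,
for otherwise some $\varphi_t$ would contract that leaf into itself, and $\Mh$
would contain a closed orbit. So if $V$ is a strong unstable leaf, with
backward endpoint $V^-$, then $x \mapsto x^+$ is a continuous bijection from
$V$ to $\partial\Nt \setminus \{V^-\}$. By invariance of domain it is a
homeomorphism.

From now on the hypotheses of Theorem 1 are in force. A geodesic flow is
conjugate to its time reversal, so we may suppose that it is $E^{cs}$ which is
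$C^1$. Then $E^s = E^{cs} \cap \ker\lambda$ is $C^1$, and $W^s$ is a $C^1$
foliation with simply connected leaves. For $w \in W^s(z)$, let
\[
H_{z,w}: E^{cu}_z \rightarrow E^{cu}_w
\]
be the derivative of its holonomy from $W^{cu}(z)$ to $W^{cu}(w)$. Define
\[
\Phi_z : W^s(z) \rightarrow (E^u_z)^*, \qquad
\Phi_z(w)(v) = \lambda(H_{z,w}v).
\]
We call the image $S_z$ of $\Phi_z$ the set of {\em slopes} at $z$. Holonomy
commutes with the flow and $\lambda$ is invariant. Hence $H_{z,w}X = X$ and
\begin{equation}\label{flow}
\Phi_z(w) = (D\varphi_t|E^u_z)^*\, \Phi_{\varphi_t z}(\varphi_t w).
\end{equation}
For $v \in E^u_z$ we have $H_{z,w}v = Rv + \Phi_z(w)(v)X$, where
$R: E^u_z \rightarrow E^u_w$ is an isomorphism. Since
$H_{z,w'} = H_{w,w'}H_{z,w}$, this gives
\begin{equation}\label{affine}
\Phi_z(w') = \Phi_z(w) + R^*\Phi_w(w') \qquad \mbox{for all } w' \in W^s(z).
\end{equation}
So a change of base point within a leaf changes $\Phi_z$ by an affine
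isomorphism.

Now let $V$ and $V'$ be strong unstable leaves. If $x \in V$ and
$x^+ \neq (V')^-$, there is a unique $x' \in V'$ with the same forward
endpoint as $x$, and a unique number $\tau = \tau_{V,V'}(x)$ with
$\varphi_\tau x \in W^s(x')$. We call $\tau_{V,V'}$ a {\em time function} on
$V$. For three leaves,
\begin{equation}\label{cocycle}
\tau_{V,V''}(x) = \tau_{V,V'}(x) + \tau_{V',V''}(x')
\end{equation}
wherever the right side is defined.

The point $\sigma(x) = \varphi_{-\tau}(x')$ is the only intersection of
$W^s(x)$ with the weak unstable leaf containing $V'$. Thus $\sigma$ is locally
the restriction to $V$ of a stable holonomy, and is $C^1$. In the coordinates
$(t,x') \mapsto \varphi_t x'$ on that weak leaf we have $\lambda = dt$. It
follows that $\tau_{V,V'}$ is $C^1$ and
\begin{equation}\label{slope}
-\,d\tau_{V,V'}(x) = (\sigma^*\lambda)_x = \Phi_x(\sigma(x)) \in S_x .
\end{equation}
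Every slope $\Phi_x(w)$ arises in this way, with $V' = W^u(w)$.

\section{The main line of argument}

We compare two descriptions of the slopes. The first comes from the topology
of the flow. A function has a {\em pole} at $x_0$ if it is defined on a
punctured neighborhood of $x_0$ and tends to $+\infty$ at $x_0$.

\begin{lem}
In every strong unstable leaf $V$, the points at which some time function has
a pole are dense.
\end{lem}

A general fact of calculus then produces large slopes in any prescribed
direction.

\begin{prop}
Let $\tau$ be a $C^1$ function with a pole at $0 \in \R^n$, and let $p$ be a
non-zero linear form on $\R^n$. There are points $x_j \rightarrow 0$ and
numbers $\mu_j \rightarrow +\infty$ such that $d\tau(x_j) = \mu_j p$.
\end{prop}

The second description comes from the smoothness of $\lambda$.

\begin{lem}
Suppose that $\lambda \wedge (d\lambda)^n$ vanishes identically. Then for every
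$z$ there is a non-zero polynomial on $(E^u_z)^*$ which vanishes on $S_z$.
\end{lem}

Proposition 1 is proved in Section 4, and Lemma 2 in Section 5.

\bigskip

\noindent {\bf Remark.} Time functions are global forms of the temporal
distance, whose relation to $d\lambda$ is well known \cite{Li}. The common
kernel of their differentials, that is, the linear equations satisfied by the
slopes, was used by Gogolev and Rodriguez Hertz \cite{GRH}, \cite{Go}. Here
linear equations are not enough, because we do not know that the kernel of
$d\lambda$ is invariant under holonomy. Polynomial behavior along contracted
leaves is familiar from the theory of normal forms \cite{GK}. Polynomial
relations among jets of leaves, and the geometry of endpoints at infinity, are
both used in \cite{OA} for geodesic flows, where the contact form is given.
Our proof does not rely on the results of these papers.

\bigskip

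\noindent {\bf Proof of Lemma 1.}
Let $q \in \Mh$ project to a periodic point of $M$, so that
$\gamma q = \varphi_\ell q$ for some $\gamma \in \Gamma$ and $\ell > 0$. Choose
$q'$ on the orbit which runs from $q^+$ to $q^-$. The isometry $\gamma$ of
$\Nt$ translates its axis towards $q^+$, and $h$ respects the orientation of
orbits. Therefore $\gamma q' = \varphi_{-\ell'} q'$ with $\ell' > 0$.

Put $W = W^u(q)$, $W' = W^u(q')$ and $\tau = \tau_{W,W'}$. As $(W')^- = q^+$,
the domain of $\tau$ is exactly $W \setminus \{q\}$. The map
$F = \gamma \circ \varphi_{-\ell}$ fixes $q$ and preserves $W$, while
$\gamma \circ \varphi_{\ell'}$ fixes $q'$ and preserves $W'$. Applying the
second map to the relation $\varphi_{\tau(x)}x \in W^s(x')$, we find
\[
\tau(Fx) = \tau(x) + \ell + \ell'.
\]
Let $K$ be a compact neighborhood of $q$ in $W$. If $x \in K$ and $x \neq q$,
the distance in $W$ from $F^{-k}x$ to $q$ tends to infinity with $k$. Let
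$k(x) \geq 0$ be the least integer with $F^{-k(x)-1}x \notin K$. Then
$k(x) \rightarrow \infty$ as $x \rightarrow q$. The point $F^{-k(x)}x$ lies in
$K \setminus F(K)$, which has compact closure in $W \setminus \{q\}$. Hence
$\tau(x) \geq k(x)(\ell + \ell') - \mbox{const}$, and $\tau$ has a pole at $q$.

Suppose $x_0 \in V$ and $x_0^+ = q^+$. The function $\tau_{V,W}$ is defined
and continuous near $x_0$. The map $x \mapsto x'$ from $V$ to $W$ is a
homeomorphism near $x_0$, and sends $x_0$ to $q$. By (\ref{cocycle}), the
function $\tau_{V,W'}$ has a pole at $x_0$. Finally, the periodic orbits of
the geodesic flow are dense, so the points $q^+$ are dense in $\partial\Nt$.
The points $x_0$ are therefore dense in $V$.
\done

\noindent {\bf Proof of Theorem 1, assuming Proposition 1 and Lemma 2.}
Suppose first that $\lambda \wedge (d\lambda)^n$ vanishes identically. Choose
a coordinate ball $U_0$ in a strong unstable leaf $V$, and use the coordinates
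to regard $S_x$ as a subset of $(\R^n)^*$ for $x \in U_0$. Let $\Theta$ be a
countable dense set of unit covectors. For $\theta \in \Theta$ and an integer
$k \geq 1$, put
\[
\Omega(\theta,k) = \Bigl\{ p : |p| > k, \
\Bigl| \frac{p}{|p|} - \theta \Bigr| < \frac1k \Bigr\},
\qquad
Z(\theta,k) = \{ x \in U_0 : S_x \cap \Omega(\theta,k) = \emptyset \}.
\]
The set $Z(\theta,k)$ is closed in $U_0$. Indeed, a slope at $x$ lying in the
open set $\Omega(\theta,k)$ equals $-d\tau(x)$ for some time function $\tau$.
Since $d\tau$ is continuous, (\ref{slope}) gives a slope in $\Omega(\theta,k)$
at every nearby point.

These closed sets cover $U_0$. For given $x$, take the polynomial of Lemma 2,
and choose $\theta \in \Theta$ at which its homogeneous part of top degree is
not zero. For large $k$ the polynomial has no zero in $\Omega(\theta,k)$, so
$x \in Z(\theta,k)$.

By Baire's theorem, some $Z(\theta,k)$ contains a non-empty open set $U$. By
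Lemma 1, some time function $\tau$ has a pole in $U$. Proposition 1, applied
with $p = -\theta$, gives $x \in U$ with $-d\tau(x) = \mu\theta$ and $\mu > k$.
By (\ref{slope}) this covector lies in $S_x \cap \Omega(\theta,k)$, which is a
contradiction.

So $\lambda \wedge (d\lambda)^n$ is non-zero somewhere. That it is then
non-zero everywhere is essentially a theorem of Liv\v{s}ic and Sinai
\cite{LS}, and we recall the reason. On $M$, let $\rho \geq 0$ be the density
of $|\lambda \wedge (d\lambda)^n|$ with respect to Riemannian volume, and let
$J_t$ be the Jacobian of $\varphi_t$. The function $\rho$ is continuous, and
$\rho = (\rho \circ \varphi_t) J_t$. Exponential contraction gives $c > 0$
such that $J_t(w) \geq c J_t(z)$ for all $t \geq 0$ and
$w \in W^s_{loc}(z)$. If $\rho(z) > 0$ and $\varphi_{t_j} z \rightarrow z$
with $t_j \rightarrow +\infty$, then also $\varphi_{t_j} w \rightarrow z$, and
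so
\[
\rho(w) \geq c\, \rho(z).
\]
By Poincar\'e recurrence such points $z$ are dense in $\{\rho > 0\}$, so by
continuity the inequality holds for all $z$ in this set. Thus $\{\rho > 0\}$
is a union of stable leaves. In the same way it is a union of unstable leaves,
and it is invariant under the flow. By local product structure and
connectedness, it is all of $M$.
\done

\section{Near a pole the differential takes every direction}

This section contains the proof of Proposition 1, which is a touching argument
in the style of Alexandrov. Set $\tau(0) = +\infty$, let $B$ be a closed ball
about $0$ on which $\tau$ is defined, and let $T_0$ be the maximum of $\tau$
on $\partial B$. For $T > T_0$ the set
\[
K_T = \{ x \in B : \tau(x) \geq T \}
\]
is a compact neighborhood of $0$ contained in the interior of $B$. These sets
shrink to $\{0\}$ as $T \rightarrow \infty$. The function
\[
s(T) = \max_{x \in K_T} \, (-p(x))
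\]
is positive and non-increasing. It is therefore differentiable almost
everywhere, with integrable derivative. So there are points of
differentiability $T_j \rightarrow \infty$ with $s'(T_j) \rightarrow 0$.

Let $x_j \in K_{T_j}$ be a point where the maximum is attained. Then
$x_j \rightarrow 0$, and $x_j \neq 0$ because $s > 0$. A non-zero linear form
has no local maximum, so $x_j$ is not interior to $K_{T_j}$, and
$\tau(x_j) = T_j$. For $x$ near $x_j$ we have $x \in K_{\tau(x)}$, whence
\[
s(\tau(x)) + p(x) \geq 0,
\]
with equality at $x_j$. The left side is differentiable at $x_j$, so
$s'(T_j)\, d\tau(x_j) + p = 0$. This forces $s'(T_j) < 0$, and we may take
$\mu_j = -1/s'(T_j)$.
\done

\section{Degenerate slopes satisfy a polynomial equation}

It remains to prove Lemma 2. Choose $T > 0$ so that $f = \varphi_T$ satisfies
$\|Df|E^s\| \leq 1/4$, and fix $\Lambda \geq 4$ with
$\|Df^{\pm 1}\| \leq \Lambda/4$. The local strong stable manifolds are
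$C^\infty$ discs, uniformly bounded in each $C^m$ norm. Starting from the
exponential map at $z$ and straightening $W^s_{loc}(z)$, we obtain charts
$\psi_z(u,y)$ on a fixed neighborhood of the origin in $\R^n \times \R^{n+1}$
with the following properties.
\begin{itemize}
\item $\psi_z(0,0) = z$ and $\psi_z(u,0) \in W^s(z)$.
\item The derivative at the origin maps the two factors isometrically onto
$E^s_z$ and $E^{cu}_z$.
\item For each $m$, the $C^m$ norms of $\psi_z^{\pm 1}$ are bounded
independently of $z$.
\end{itemize}
Let $B$ be a small closed ball about $0$ in $\R^n$, independent of $z$. We
write $\| \cdot \|_m$ for the $C^m$ norm on $B$. We take $B$ so small that,
read in the charts at $z$ and $fz$, the map $f$ has Lipschitz constant at most
$1/2$ on $B \times \{0\}$.

The stable foliation is only $C^1$, so $\Phi_z$ is at first sight only
continuous. In fact it is uniformly smooth.

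\begin{lem}
The map $u \mapsto \Phi_z(\psi_z(u,0))$ is $C^\infty$ on $B$, and for each $m$
its $C^m$ norm is bounded independently of $z$. The derivative of $\Phi_z$ at
$z$ is given by
\[
\bigl( D\Phi_z(\xi) \bigr)(v) = d\lambda(\xi,v),
\qquad \xi \in E^s_z, \ v \in E^u_z.
\]
\end{lem}

\noindent {\bf Proof of Lemma 2, assuming Lemma 3.}
We construct an auxiliary polynomial by counting constants, as in
transcendence theory.

Since $\lambda$ vanishes on the strong leaves, $d\lambda$ vanishes on
$E^s \times E^s$ and on $E^u \times E^u$. The hypothesis therefore says that
the pairing $d\lambda: E^s \times E^u \rightarrow \R$ is degenerate at every
point. By Lemma 3 and (\ref{affine}), $\Phi_z$ is smooth on all of $W^s(z)$
and has rank less than $n$ everywhere. Let $r < n$ be its largest rank. By
(\ref{affine}) again, we may move the base point within its leaf and suppose
that the rank is $r$ at $z$. It is then constant near $z$, so in suitable
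local coordinates $\Phi_z$ depends on only $r$ variables.

Fix an integer $b$ with $2^b > \Lambda$. Let $d$ be a large integer, and put
$m = bd$. The polynomials $Q$ of degree at most $d$ on $(E^u_z)^*$ form a
space of dimension at least $d^n/n!$. To require that all derivatives of
\[
G = Q \circ \Phi_z
\]
of order $0, \ldots, m-1$ vanish at $z$ is to impose at most
$m^r \leq (bd)^{n-1}$ linear conditions. For large $d$ there is a non-zero
solution $Q$. We claim that $G$ vanishes on the whole leaf.

Put $z_j = f^j z$ and $G_j(u) = G(f^{-j}\psi_{z_j}(u,0))$. By (\ref{flow}),
\[
G_j(u) = Q\Bigl( (Df^j|E^u_z)^*\, \Phi_{z_j}(\psi_{z_j}(u,0)) \Bigr).
\]
By Lemma 3, the argument of $Q$ has $C^m$ norm $O(\Lambda^j)$. Hence
$\|G_j\|_m \leq C\Lambda^{jd}$, with $C$ independent of $j$. The derivatives
of $G_j$ of order less than $m$ vanish at $0$.

Let $w$ be any point of $W^s(z)$. For large $j$ we have
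$f^j w = \psi_{z_j}(u_j,0)$, with $u_j \in B$ and $|u_j| = O(2^{-j})$.
Taylor's formula gives
\[
|G(w)| = |G_j(u_j)| = O\bigl( \Lambda^{jd}\, 2^{-jm} \bigr)
= O\bigl( (\Lambda/2^b)^{jd} \bigr).
\]
Letting $j \rightarrow \infty$, we get $G(w) = 0$. Thus $Q$ vanishes on $S_z$.
\done

\noindent {\bf Proof of Lemma 3.}
No constant in this proof depends on $z$. In the chart $\psi_z$, the space
$E^s$ at $(u,y)$ is the graph of a linear map
$e_z(u,y): \R^n \rightarrow \R^{n+1}$. The maps $e_z$ are uniformly bounded in
$C^1$, and $e_z(u,0) = 0$. By a {\em plaque} at $z$ we mean a solution
$g: B \rightarrow \R^{n+1}$ of
\[
Dg(u) = e_z(u,g(u)).
\]
Its graph is a piece of a strong stable leaf. If $B$ is small, Gronwall's
inequality along segments of $B$ gives $\delta_1 > 0$ such that each point
$(u,y)$ with $u \in B$ and $|y| \leq \delta_1$ lies on the graph of a unique
plaque $g$, and
\begin{equation}\label{gronwall}
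\|g\|_0 \leq 2|y|.
\end{equation}
These plaques have uniformly bounded first derivatives. By the stable manifold
theorem they satisfy $\|g\|_m \leq C_m$ for every $m$. Our first task is to
improve this, for small plaques, to
\begin{equation}\label{reverse}
\|g\|_m \leq C'_m \|g\|_0 .
\end{equation}

In the charts at $z$ and $fz$ the map $f$ preserves $\{y = 0\}$. So it has the
form
\[
(u,y) \mapsto \bigl( A(u,y), \, L(u,y)y \bigr),
\]
where $A$ and the matrix $L$ are uniformly bounded in each $C^m$ norm. At the
origin, $\|\partial_u A\| \leq 1/4$, $\partial_y A = 0$, and $L$ represents
$Df|E^{cu}_z$. If $B$ and $\delta_0 \in (0, \delta_1/\Lambda)$ are small
enough, then for every plaque $g$ with $\|g\|_0 \leq \delta_0$ the map
$a(u) = A(u,g(u))$ sends $B$ into $B$, and
\[
\|Da\|_0 \leq 1/2, \qquad \|L(u,g(u))^{\pm 1}\| \leq \Lambda/2 .
\]
The image of the graph of $g$ is connected and tangent to $E^s$. By uniqueness
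for ordinary differential equations, it lies in the graph of a plaque $g_1$ at
$fz$. By (\ref{gronwall}) we have $\|g_1\|_0 \leq \Lambda\|g\|_0$, and
\[
g(u) = L(u,g(u))^{-1} g_1(a(u)).
\]
The maps $a$ and $L(\cdot,g(\cdot))^{-1}$ are uniformly bounded in $C^m$,
because $g$ is. Differentiating $m$ times, we obtain
\[
\|D^m g\|_0 \leq \Lambda\, 2^{-m} \|D^m g_1\|_0 + C\|g_1\|_{m-1}.
\]
It is enough to prove (\ref{reverse}) for large $m$, so suppose that
$2^m \geq 4\Lambda^2$. The interpolation inequality
$\|g_1\|_{m-1} \leq \epsilon\|D^m g_1\|_0 + C_\epsilon\|g_1\|_0$, with
$\epsilon$ small, then gives
\begin{equation}\label{step}
\|D^m g\|_0 \leq \frac{1}{2\Lambda} \|D^m g_1\|_0 + C\|g_1\|_0 ,
\end{equation}
with a new constant $C$ depending on $m$.

Let $\delta = \|g\|_0 \in (0,\delta_0]$, and let $k$ be the least integer with
$\Lambda^k\delta > \delta_0$. We may repeat the construction $k$ times. This
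produces plaques $g_j$ at $f^jz$ with $\|g_j\|_0 \leq \Lambda^j\delta$, for
$j \leq k$. Iterating (\ref{step}),
\[
\|D^m g\|_0 \leq (2\Lambda)^{-k} C_m
+ C\sum_{j=0}^{k-1} (2\Lambda)^{-j}\Lambda^{j+1}\delta
\leq \Bigl( \frac{C_m}{\delta_0} + 2C\Lambda \Bigr)\delta .
\]
Together with interpolation, this proves (\ref{reverse}) for
$\|g\|_0 \leq \delta_0$.

Now let $v \in E^u_z$ be a unit vector, identified by the chart with a vector
in $\R^{n+1}$. Let $g^s$ be the plaque through $(0,sv)$, so that $g^0 = 0$.
The holonomy is $C^1$, so $g^s/s$ converges pointwise to a map $\eta$ as
$s \rightarrow 0$. By (\ref{gronwall}) and (\ref{reverse}),
$\|g^s/s\|_m \leq 2C'_m$ for every $m$. By the Arzel\`a--Ascoli theorem,
$\eta$ is $C^\infty$, it satisfies the same bounds, and the convergence holds
in every $C^m$ norm.

Let $Y$ be the vector field $(0,\eta(u))$ in the chart. At $w = \psi_z(u,0)$,
both $Y$ and $H_{z,w}v$ are images of $v$ under the derivative of a stable
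holonomy. Only the transversals differ, so the two vectors agree modulo
$E^s_w$. As $\lambda$ vanishes on $E^s$,
\[
\Phi_z(w)(v) = \lambda_w(Y).
\]
Since $\lambda$ is $C^\infty$, the first assertion of the lemma follows.

For the second, write $\iota_s(u) = \psi_z(u,g^s(u))$. The image of $\iota_s$
lies in a strong stable leaf, so $\iota_s^*\lambda = 0$ for all small $s$. As
$g^s/s \rightarrow \eta$ in $C^1$, we may differentiate at $s = 0$. Cartan's
formula gives
\[
\iota_0^*\bigl( d(\lambda(Y)) + i_Y d\lambda \bigr) = 0 .
\]
At $z$ we have $Y = v$, and this identity reads
$\bigl(D\Phi_z(\xi)\bigr)(v) = d\lambda(\xi,v)$.
\done

\end{document}
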